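# The critical regularity of Thompson–Stein and Bieri–Strebel groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no Thompson–Stein group with slope group of rank at least two acts faithfully by $C^1$ diffeomorphisms on a one-manifold. In particular, every $C^1$ action of $T(2,3)$ on the circle is trivial. More generally, we determine the optimal Hölder regularity of every group $T_{r,\Lambda,A}$. A faithful $C^1$ action exists exactly when $\Lambda$ is generated by a Pisot number $\lambda$ and $A$ lies in a multiple of $\mathbb Z[\lambda^{\pm1}]$. If this $\lambda$ is irrational, a faithful $C^{1+\alpha}$ action exists exactly when $\vartheta\lambda^\alpha<1$, where $\vartheta$ is the largest modulus of the other conjugates of $\lambda$.

## 1. Introduction

Let $\Lambda\ne\{1\}$ be a subgroup of $\mathbb R_{>0}$, let $A\neq\{0\}$ be a subgroup of $\mathbb R$ with $\Lambda A=A$, and let $r\in A$ be positive. We consider the following groups.

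- $T=T_{r,\Lambda,A}$ consists of the orientation-preserving piecewise linear (PL) homeomorphisms of $\mathbb R/r\mathbb Z$ that preserve $A/r\mathbb Z$, have slopes in $\Lambda$, and have finitely many breaks, all in $A/r\mathbb Z$.
- $F\le T$ is the stabiliser of $0$.
- $B\le F$ consists of the elements with compact support in $(0,r)$, and $S=[B,B]$.

The *Thompson–Stein groups* $T_{r,(n_i)}$ and $F_{r,(n_i)}$ correspond to $\Lambda=\langle n_1,\dots,n_p\rangle$ and $A=\mathbb Z[1/(n_1\cdots n_p)]$, where the $n_i\geq 2$ are multiplicatively independent integers and $r$ is an integer. We write $T(2,3)=T_{1,(2,3)}$.

One-manifolds are connected, and may be non-compact or have boundary. Regularity conditions are local. The class $C^{1+1}$ means Lipschitz derivative, and $C^{1+\mathrm{bv}}$ means continuous derivative of bounded variation.

### Previous results

Ghys and Sergiescu [GS] proved that Thompson's group $T_{1,(2)}$ is conjugate to a group of $C^\infty$ diffeomorphisms. For $p\ge2$ the following was known.

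- Liousse [L, Theorem 3] proved that $T_{1,(2,n_2,\dots,n_p)}$ has no faithful $C^k$ action on the circle when $k$ exceeds a bound that depends on Diophantine properties of the $\log n_i$.
- Bonatti, Lodha and Triestino [BLT] lowered this to $k=2$. They posed the problem of proving that $T(2,3)$ has no $C^1$ action on the circle [BLT, §4.3].
- Brum, Matte Bon, Rivas and Triestino [BMRT] proved that $F_{1,(n_i)}$ has no faithful $C^{1+\alpha}$ action on the line, for any $\alpha>0$.

To my knowledge the last result is the strongest available, and the $C^1$ case was open.

### New results

A *Pisot number* is a real algebraic integer $\lambda>1$ whose other conjugates have modulus less than $1$. Integers $\lambda\geq2$ are included. We say that $(\Lambda,A)$ is of **Pisot type** if $\Lambda=\langle\lambda\rangle$ with $\lambda$ Pisot, and $A\subset t\,\mathbb Z[\lambda^{\pm1}]$ for some real $t\neq0$.

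For an irrational Pisot number $\lambda$, let $\vartheta$ be the largest modulus of its other conjugates, and put
$$\alpha_\lambda=\frac{\log(1/\vartheta)}{\log\lambda}.$$
The norm of $\lambda$ is a nonzero integer, so $\lambda\vartheta\geq1$ and $0<\alpha_\lambda\le1$.

**Theorem.** *Let $\Lambda,A,r$ be arbitrary as above.*

**(a)** *If $(\Lambda,A)$ is not of Pisot type, every $C^1$ action of $S$ on a one-manifold is trivial. In particular, neither $F$ nor $T$ has a faithful $C^1$ action on a one-manifold.*

**(b)** *Suppose $(\Lambda,A)$ is of Pisot type with $\lambda\notin\mathbb Z$. For each $0\le\alpha<\alpha_\lambda$, the standard action of $T$ is topologically conjugate to a $C^{1+\alpha}$ action. Every action of $S$ on a one-manifold of class $C^{1+\alpha_\lambda}$, or of class $C^{1+\mathrm{bv}}$, is trivial.*

**(c)** *If $(\Lambda,A)$ is of Pisot type with $\lambda\in\mathbb Z$, the standard action of $T$ is topologically conjugate to a $C^\infty$ action.*

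Parts (a) and (b) are the new results. Part (c) is essentially the theorem of Ghys and Sergiescu, and is included to complete the classification.

**Corollary 1.** *Let $p\ge2$. Every $C^1$ action of $F_{r,(n_i)}$ on a one-manifold has abelian image, and every such action of $T_{r,(n_i)}$ has metabelian image. Every such action of $T(2,3)$ is trivial.*

*Proof.* The group $\Lambda$ is not cyclic, so (a) applies. The derived groups $F'_{r,(n_i)}$ and $T''_{r,(n_i)}$ are simple [St], and they contain the nontrivial perfect group $S$ (see §2). The group $T(2,3)$ is itself simple [St; BLT, §7.3]. ∎

This is the optimal form of Liousse's non-smoothability theorem, since PL homeomorphisms are bi-Lipschitz. It also solves the problem posed in [BLT].

Since $\mathbb Z[1/m]$ is a principal ideal domain, the Theorem gives a converse to the Ghys–Sergiescu theorem.

**Corollary 2.** *The group $T_{r,\Lambda,A}$ embeds in $\mathrm{Diff}^2(S^1)$ if and only if $\Lambda=\langle m\rangle$ and $A=t\,\mathbb Z[1/m]$ for an integer $m\geq2$ and some $t>0$.*

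Here are some examples with $\Lambda=\langle\lambda\rangle$ and $A=\mathbb Z[\lambda^{\pm1}]$.

| $\lambda$ | exponents $s\ge1$ for which $T$ embeds in $\mathrm{Diff}^s(S^1)$ |
|---|---|
| $3/2$, $\sqrt2$, a Salem number, a transcendental number | none |
| $1+\sqrt3$ | $s<2-\log2/\log(1+\sqrt3)\approx1.31$ |
| the real root of $x^3-x^2-x-1$ | $s<3/2$ |
| the golden ratio | $s<2$ |
| an integer | all |

### Methods and credit

The main new ingredient is Proposition 5, a rigidity statement for cocycles over the affine group that needs no modulus of continuity.

Several other ideas come from earlier work. The incompatibility of hyperbolic fixed points with break points is used in [BLT]. Finding contraction and controlling distortion along random compositions follows Deroin, Kleptsyn and Navas [DKN]. We use Pisot's theorem as Salem did for Bernoulli convolutions [Sa]. The construction in §6 extends the neutral fixed point construction of [GS].

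## 2. Preliminaries

Let $A_0$ be the subgroup generated by the numbers $(\ell-1)a$ with $\ell\in\Lambda$ and $a\in A$. It is $\Lambda$-invariant and dense in $\mathbb R$. Since $(\ell-1)A\subset A_0\subset A$, the pair $(\Lambda,A_0)$ is of Pisot type if and only if $(\Lambda,A)$ is. Put
$$\Gamma=\{x\mapsto \ell x+a:\ \ell\in\Lambda,\ a\in A_0\}.$$

### Quoted results

**(Q1)** [BS; St, Appendix]. If two compact intervals have endpoints in $A$ and positive lengths congruent modulo $A_0$, then some PL homeomorphism with slopes in $\Lambda$ and breaks in $A$ maps one onto the other.

**(Q2)** [BMRT, first main theorem and the discussion preceding it]. Call $G\le\mathrm{Homeo}_+(\mathbb R)$ *locally moving* if, for every open interval $U$, the elements of $G$ supported in $U$ have no common fixed point in $U$. Let $G$ be locally moving, and let $G_c$ be its subgroup of compactly supported elements. Then $[G_c,G_c]$ is simple. Every orientation-preserving $C^1$ action of $G$ on $\mathbb R$ without global fixed points is semiconjugate either to the standard action or to a non-faithful action. Here semiconjugacy is the equivalence relation, among actions without global fixed points, given by the existence of a monotone equivariant map.

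**(Q3)** A group of PL homeomorphisms of a compact interval contains no nonabelian free group [BSq]. A group of circle homeomorphisms with no nonabelian free subgroup preserves a probability measure [M].

**(Q4)** (Pisot; see [Sa, Chapter I]). If $\lambda>1$, $\xi\in\mathbb R\setminus\{0\}$ and $\sum_k\operatorname{dist}(\xi\lambda^k,\mathbb Z)^2<\infty$, then $\lambda$ is Pisot and $\xi\in\mathbb Q(\lambda)$. Also, every Pisot number exceeds $1.3$ [Si].

**(Q5)** (Denjoy's inequality; see [H, Chapter VI]). Let $f$ be a piecewise $C^1$ circle homeomorphism with irrational rotation number, such that $\log f'$ has finite total variation $V$. Then $|\log (f^q)'|\le V$ almost everywhere, for each denominator $q$ of a convergent of the rotation number.

**(Q6)** [R]. For $\lambda>1$, the map $x\mapsto\lambda x \bmod 1$ of $[0,1)$ preserves a probability measure whose density is bounded above and bounded away from zero.

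We also use the following elementary fact twice.

**Ordering principle.** *Finitely many reals of absolute value at most $c$, with sum $t$, can be ordered so that all partial sums have absolute value at most $|t|+c$.*

To see this, choose a term of sign opposite to the current sum for as long as possible, taking any term when the sum is zero. After that, the partial sums move monotonically to $t$.

### Realising affine maps

Conjugating by a translation by an element of $A$, regard $B$ and $S$ as acting on an open interval $I\ni0$. Now divide the coordinate by a small positive element of $A_0$. This preserves Pisot type and lets us assume that
$$1\in A_0,\qquad [-M,M]\subset I,$$
where $M\geq1$ is any prescribed integer.

**Lemma 3.** *Let $J\subset I$ be a compact interval. Every $\gamma\in\Gamma$ with $\gamma J\subset I$ agrees on $J$ with an element of $S$. So does every element of $B$.*

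*Proof.* Enlarge $J$ slightly so that it is nondegenerate with endpoints in $A$. Choose $y_1,y_2\in A\cap I$ with $J\cup\gamma J\subset(y_1,y_2)$. We have $\gamma x-x\in A_0$ for $x\in A$, so (Q1) extends $\gamma|_J$ to an element of $B$ supported in $[y_1,y_2]$.

Now let $g\in B$, and let $K\subset I$ be a compact interval containing $J$ and the support of $g$. Some element of $\Gamma$ with small slope maps $K$ into $I\setminus K$. By the first paragraph, some $k\in B$ does too. Then $gkg^{-1}k^{-1}\in S$ agrees with $g$ on $K$. ∎

The proof works with any open subinterval in place of $I$. Hence $S$ and $B$ are locally moving, and all their orbits are dense in $I$. By (Q2), $S$ is simple. It is infinite, hence perfect.

### The semiconjugacy and the derivative cocycle

Suppose that $S$ has a nontrivial $C^1$ action $\rho$ on a one-manifold. Since $S$ is perfect, $\rho$ preserves orientation.

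If the manifold is the circle, (Q3) gives an invariant probability measure. The rotation number is then a homomorphism, and so vanishes on $S$. Thus every element has a fixed point, and therefore fixes the support of the measure pointwise.

In all cases we may therefore restrict to a component of the complement of the global fixed set, which we identify smoothly with $\mathbb R$. Since $S$ is simple, (Q2) gives a monotone map
$$h:\mathbb R\to I,\qquad h\circ\rho(g)=g\circ h .$$
Its image is invariant, hence dense, so $h$ is continuous and onto. We may assume that $h$ is nondecreasing. Its fibres are compact intervals, and all but countably many are points. Put
$$\mu(U)=|h^{-1}(U)|,$$
where $|\cdot|$ is Lebesgue measure. Then $\mu$ is a locally finite measure on $I$ with full support, possibly with atoms.

For $g\in S$ and $x\in I$ define
$$c(g,x)=\begin{cases}\log\rho(g)'(y)&\text{if }h^{-1}(x)=\{y\},\\[2pt] \log\big(\mu\{gx\}/\mu\{x\}\big)&\text{otherwise.}\end{cases}$$
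Then $c(g_1g_2,x)=c(g_1,g_2x)+c(g_2,x)$. By the mean value theorem,
$$c(g,x)=\log\rho(g)'(y)\quad\text{for some }y\in h^{-1}(x).\tag{1}$$
So $c(g,\cdot)$ is locally bounded, and it is continuous at every point that is not an atom of $\mu$.

**Lemma 4.** *If $g\in S$ fixes $0$, then $c(g,0)=0$. Moreover,*
$$\lim_{t\downarrow0}\frac{\mu[0,2t)}{\mu[0,t)}=1.\tag{2}$$

*Proof.* Both claims are clear if $0$ is an atom, so suppose that $h^{-1}(0)=\{y\}$.

Suppose $k\in S$ is the identity on a one-sided neighbourhood of $0$. Then $\rho(k)$ fixes the endpoints of the fibres over that neighbourhood. These accumulate at $y$, so $\rho(k)'(y)=1$.

The map equal to $g$ on the left of $0$ and to the identity on the right belongs to $B$. By Lemma 3 it agrees near $0$ with some $k\in S$. The previous observation applies to both $k$ and $k^{-1}g$, so $\rho(g)'(y)=1$.

Finally, take $g\in S$ equal to $x\mapsto\ell x$ near $0$, with $\ell\ge2$. Then $\mu[0,\ell t)/\mu[0,t)\to\rho(g)'(y)=1$, which implies (2). ∎

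## 3. A rigidity estimate for affine cocycles

This section does not involve the action $\rho$. Call a function on a subgroup of $\mathbb R$ **tame** if it is the restriction of a locally bounded function on $\mathbb R$ with at most countably many discontinuities. For $\lambda>1$ put
$$\Sigma_n=\Big\{\sum_{i=1}^n\epsilon_i\lambda^{-i}:\ \epsilon_i\in\{-1,0,1\}\Big\}.$$

**Proposition 5.** *Let $\lambda>1$, and let $A\le\mathbb R$ satisfy $1\in A=\lambda A$. Suppose that $(\langle\lambda\rangle,A)$ is not of Pisot type. Let $\beta:A\to\mathbb R$ be such that the functions*
$$x\mapsto\beta(\lambda x)-\beta(x),\qquad x\mapsto\beta(x+a)-\beta(x)\quad(a\in A)$$
*are tame. Then*
$$\max_{s\in\Sigma_n}|\beta(s)+\beta(-s)|=o(n).$$

The idea is to write $\beta(s)+\beta(-s)$, up to a bounded error, as a sum of $n$ second differences along an auxiliary orbit that we are free to choose. We choose it at random, spread over a region of size $N$. Outside Pisot type this orbit equidistributes, and the expected second differences are $O(1/N)$.

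*Proof.* There are three cases.

1. $\lambda$ is not Pisot. Put $d=1$ and $\pi(v)=v$.
2. $\lambda$ is Pisot and there is $\zeta\in A\setminus\mathbb Q(\lambda)$. Put $d=2$ and $\pi(v_1,v_2)=v_1+\zeta v_2$.
3. $\lambda$ is Pisot and $A\subset\mathbb Q(\lambda)$. Put $d=1$ and $\pi(v)=v$.

In each case $\pi:\mathbb R^d\to\mathbb R$ is linear, and $V=\pi^{-1}(A)$ is a $\lambda$-invariant group containing $\mathbb Z^d$. Let $\mathbf e_i$ be the standard basis vectors. Write $\lfloor v\rfloor$ and $\{v\}$ for coordinatewise integer and fractional parts, and put $\mathrm e(x)=\exp(2\pi i x)$.

**Step 1: a function of linear growth.** For $v\in V$ define
$$b(v)=\beta(\pi\{v\}),\qquad\phi(v)=b(\lambda v)-b(v).$$
The function $b$ is $\mathbb Z^d$-periodic. We claim that $\phi$ extends to a Borel function on $\mathbb R^d$ that is continuous almost everywhere and satisfies
$$|\phi(v)|\le C(1+|v|).\tag{3}$$

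Put $x=\pi\{v\}$ and
$$t=\pi\{\lambda v\}-\lambda x=\lambda\pi\lfloor v\rfloor-\pi\lfloor\lambda v\rfloor.$$
Both $x$ and $t$ are bounded independently of $v$, and
$$\phi(v)=\big[\beta(\lambda x)-\beta(x)\big]+\big[\beta(\lambda x+t)-\beta(\lambda x)\big].$$
The number $t$ is a sum of $O(1+|v|)$ terms from the finite set $\{\pm\pi(\mathbf e_i),\pm\lambda\pi(\mathbf e_i)\}$. Order these terms so that the partial sums are uniformly bounded, and telescope the second bracket. This writes $\phi(v)$ as a sum of $O(1+|v|)$ values of finitely many fixed tame functions, at uniformly bounded arguments.

The ordering can be chosen to depend only on $(\lfloor v\rfloor,\lfloor\lambda v\rfloor)$. On each box where this pair is constant, define $\phi$ by the same formula, using fixed extensions of the tame functions to $\mathbb R$. Then (3) holds, and the discontinuities of $\phi$ lie in countably many affine hyperplanes. This proves the claim.

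**Step 2: a random orbit.** Fix a Schwartz probability density $p$ on $\mathbb R^d$ whose Fourier transform is supported in $(-\frac12,\frac12)^d$. For example, normalise $|\hat\chi|^2$, where $\chi\neq0$ is smooth and supported in $(-\frac14,\frac14)^d$. For $N\ge1$ put $p_N(u)=N^{-d}p(u/N)$. Poisson summation gives, for $j\in\mathbb Z^d$,
$$\sum_{u\in\theta+\mathbb Z^d}p_N(u)\,\mathrm e(\lambda j\cdot u)=\sum_{j'\in\mathbb Z^d}\hat p_N(j'-\lambda j)\,\mathrm e(j'\cdot\theta).\tag{4}$$
Taking $j=0$ shows that $p_N$ defines a probability distribution on every coset of $\mathbb Z^d$.

Call a random vector $v\in V$ *admissible* if it is bounded and $\pi(v)$ takes finitely many values. Given such a $v$, choose successively
$$u_0\in v+\mathbb Z^d,\qquad u_{k+1}\in\lambda u_k+\mathbb Z^d,$$
each time using the distribution $p_N$ on the coset. All the $u_k$ lie in $V$.

*Claim. For each $N$ and each finite set $\mathcal J\subset\mathbb Z^d\setminus\{0\}$, there is an admissible $v$ such that*
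$$\lim_{k\to\infty}\mathbb E\,\mathrm e(j\cdot u_k)=0\qquad(j\in\mathcal J).\tag{5}$$

Fix $j\in\mathcal J$. Put $j_0=j$, let $j_{i+1}$ be an integer vector nearest to $\lambda j_i$, and put $\delta_i=j_{i+1}-\lambda j_i$. All the $j_i$ are nonzero. On the right of (4), only the term $j'=j_1$ can be nonzero. Iterating gives
$$\mathbb E\,\mathrm e(j\cdot u_k)=\Big(\prod_{i<k}\hat p_N(\delta_i)\Big)\,\mathbb E\,\mathrm e(j_k\cdot v).\tag{6}$$
The function $\hat p_N$ has compact support and modulus less than $1$ away from $0$, and $p_N$ has positive definite covariance. Hence $|\hat p_N(\delta)|\le\exp(-c_N|\delta|^2)$ for some $c_N>0$. So if $\sum|\delta_i|^2=\infty$, then (5) holds for this $j$ and every $v$.

Otherwise call $j$ *exceptional*, and put $\xi=\lim\lambda^{-k}j_k$. The sequence
$$\lambda^k\xi-j_k=\sum_{i\ge0}\lambda^{-i-1}\delta_{k+i}$$
is square summable. In particular $\xi\ne0$. By (Q4), $\lambda$ is Pisot and $\xi\in\mathbb Q(\lambda)^d$.

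In case 1 there are therefore no exceptional vectors, and we take $v=0$.

In case 2 take $v=U\cdot(-\zeta,1)$ with $U$ uniform in $[0,1]$. Then $\pi(v)=0$. For exceptional $j$ we have $\xi_2-\zeta\xi_1\ne0$, because $\zeta\notin\mathbb Q(\lambda)$. Thus $|j_k\cdot(-\zeta,1)|\to\infty$, and $\mathbb E\,\mathrm e(j_k\cdot v)\to0$.

In case 3 put $\mathcal O=\mathbb Z[\lambda]$, and let $\operatorname{Tr}$ be the trace from $\mathbb Q(\lambda)$ to $\mathbb Q$. The dual lattice $\{y:\operatorname{Tr}(y\mathcal O)\subset\mathbb Z\}$ lies in $q^{-1}\mathcal O$ for some integer $q\geq1$. Let $j$ be exceptional. Since the pair is not of Pisot type, there is
$$w\in A\setminus(q\xi)^{-1}\mathbb Z[\lambda^{\pm1}].$$
Choose an integer $Q\geq1$ with $Q\xi w\in\mathcal O$. For every $k\ge0$, the map $z\mapsto\mathrm e(\operatorname{Tr}(\lambda^k\xi wz))$ is a character of $\mathcal O/Q\mathcal O$, and it is nontrivial by the choice of $w$. Let $z$ be uniform on a set of representatives of $\mathcal O/Q\mathcal O$. Since $\lambda$ is Pisot,
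$$j_kwz-\operatorname{Tr}(\lambda^k\xi wz)\to0,$$
and so $\mathbb E\,\mathrm e(j_kwz)\to0$. Let $v$ be the sum of independent variables $wz$ of this form, one for each exceptional $j\in\mathcal J$. Then $v$ is admissible, and (6) gives (5). This proves the Claim.

**Step 3: telescoping.** For a function $G$ write
$$\Delta_tG(u)=G(u+t\mathbf e_1)+G(u-t\mathbf e_1)-2G(u).$$
Let $s=\sum_{i\le n}\epsilon_i\lambda^{-i}\in\Sigma_n$, and put $s_k=\sum_{k<i\le n}\epsilon_i\lambda^{k-i}\in A$. Then
$$s_0=s,\qquad s_n=0,\qquad s_{k+1}\equiv\lambda s_k \pmod 1,\qquad |s_k|\le R:=\frac1{\lambda-1}.$$
Periodicity of $b$ gives $\Delta_{s_{k+1}}b(u_{k+1})-\Delta_{s_k}b(u_k)=\Delta_{s_k}\phi(u_k)$. Summing over $k$, we get
$$\Delta_sb(v)=-\sum_{k<n}\Delta_{s_k}\phi(u_k).$$

Now $b(v\pm s\mathbf e_1)=\beta(\pm s+a_\pm)$, where $a_\pm=\pi(v)-\pi\lfloor v\pm s\mathbf e_1\rfloor$. By admissibility, $a_\pm$ and $\pi\{v\}$ lie in a finite subset of $A$ that is independent of $n$ and $s$. Tame functions are locally bounded, so
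$$\beta(s)+\beta(-s)=-\sum_{k<n}\mathbb E\,\Delta_{s_k}\phi(u_k)+O(1),\tag{7}$$
uniformly in $n$ and $s$. The expectations exist by (3) and the rapid decay of $p_N$.

**Step 4: averaging.** Put $\Psi(t)=\int\phi(u+t\mathbf e_1)p_N(u)\,du$. Moving the derivatives onto $p_N$ and using (3), we get for $|t|\le R$
$$|\Psi''(t)|\le CN^{-2}\int(1+R+N|u|)\,|\partial_1^2p(u)|\,du .$$
Hence, with $C'$ independent of $N$,
$$|\Psi(t)+\Psi(-t)-2\Psi(0)|\le C'/N\qquad(|t|\le R).\tag{8}$$

Fix $N$ and $\eta>0$. For $\ell\geq C$ consider the Lipschitz functions
$$\phi^+(u)=\sup_{u'}\big(\phi(u')-\ell|u-u'|\big),\qquad \phi^-(u)=\inf_{u'}\big(\phi(u')+\ell|u-u'|\big).$$
They satisfy (3) and $\phi^-\le\phi\le\phi^+$. As $\ell\to\infty$, they converge to $\phi$ at its points of continuity. By dominated convergence we can fix $\ell$ so that
$$\int(\phi^+-\phi^-)(u)\sup_{|t|\le R}p_N(u-t\mathbf e_1)\,du<\eta .$$

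Define functions on the torus $\mathbb R^d/\mathbb Z^d$ by
$$G_t^\pm(\theta)=\sum_{u\in\theta+\mathbb Z^d}p_N(u)\,\phi^\pm(u+t\mathbf e_1),\qquad |t|\le R.$$
Their integrals are within $\eta$ of $\Psi(t)$. Conditioning on the coset of $u_k$ gives
$$\mathbb E\,G_t^-(u_k)\le\mathbb E\,\phi(u_k+t\mathbf e_1)\le\mathbb E\,G_t^+(u_k).$$

The functions $G^\pm_t$ are jointly continuous in $(t,\theta)$, so they form a compact family in the uniform norm. Choose finitely many trigonometric polynomials such that each $G_t^\pm$ is within $\eta$ of one of them. Apply the Claim to the set of their nonzero frequencies. For the resulting $v$,
$$\limsup_{k\to\infty}\ \sup_{|t|\le R}\big|\mathbb E\,\phi(u_k+t\mathbf e_1)-\Psi(t)\big|\le3\eta .$$
Together with (7) and (8), this gives
$$\limsup_{n\to\infty}\frac1n\max_{s\in\Sigma_n}|\beta(s)+\beta(-s)|\le12\eta+\frac{C'}N .$$
The left side does not depend on $\eta$ or $N$, so it is zero. ∎

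## 4. Proof of part (a)

Suppose that $(\Lambda,A)$ is not of Pisot type and that $S$ has a nontrivial $C^1$ action. We use the notation of §2.

There is $\lambda\in\Lambda$, $\lambda>1$, such that $(\langle\lambda\rangle,A_0)$ is not of Pisot type. If $\Lambda$ is cyclic, take its generator. Otherwise $\Lambda$ is dense in $\mathbb R_{>0}$, and by (Q4) any $\lambda\in\Lambda\cap(1,1.3)$ will do.

For $x\in A_0\cap[-1,1)$, choose $g\in S$ with $g(0)=x$ by Lemma 3, and put $\beta(x)=c(g,0)$. By Lemma 4 this does not depend on $g$. The cocycle identity gives
$$\beta(gx)-\beta(x)=c(g,x)\quad\text{whenever }g\in S\text{ and }x,gx\in A_0\cap[-1,1).\tag{9}$$
Extend $\beta$ to $A_0$ with period $2$.

For each $\gamma\in\Gamma$, the function $\beta\circ\gamma-\beta$ is tame. Indeed, for $i,j\in\mathbb Z$, the conditions $x\in2i+[-1,1)$ and $\gamma x\in2j+[-1,1)$ define a locally finite partition of $\mathbb R$ into intervals. On each of these intervals, Lemma 3 and (9) give a single $g\in S$ with $\beta(\gamma x)-\beta(x)=c(g,x-2i)$. Thus Proposition 5 applies to $\beta$, with $A_0$ in place of $A$.

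Choose $m$ with $\lambda^m\ge3$, and put $J=[-\frac12,\frac12]$. Choose $g_\pm\in S$ equal to $x\mapsto\lambda^{-m}(x\pm1)$ on $J$. They map $J$ to disjoint subintervals of $J$. Let $\epsilon_1,\epsilon_2,\dots$ be independent uniform signs, and put
$$W_n=g_{\epsilon_n}\cdots g_{\epsilon_1},\qquad x_n=W_n(0),\qquad l_n=\mu(W_nJ).$$
The $2^n$ possible intervals $W_nJ$ are disjoint, so $\mathbb E\,l_n\le2^{-n}l_0$.

Let $\omega$ be a bounded common modulus of continuity for $\log\rho(g_\pm)'$ on $h^{-1}(J)$. By (1) and the mean value theorem, both $c(g_{\epsilon_{k+1}},x_k)$ and $\log(l_{k+1}/l_k)$ are values of $\log\rho(g_{\epsilon_{k+1}})'$ on the interval $h^{-1}(W_kJ)$. This interval has length $l_k$. Summing and using (9), we get
$$\beta(x_n)\le\log(l_n/l_0)+\sum_{k<n}\omega(l_k).$$
Since $\mathbb E\,\omega(l_k)\to0$, Jensen's inequality gives
$$\mathbb E\,\beta(x_n)\le-n\log2+o(n).$$

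On the other hand, $x_n\in\Sigma_{mn}$, and $x_n$ and $-x_n$ have the same law. Proposition 5 therefore gives
$$\mathbb E\,\beta(x_n)=\tfrac12\,\mathbb E\big[\beta(x_n)+\beta(-x_n)\big]=o(n).$$
This contradiction proves (a). ∎

## 5. The obstructions in part (b)

Let $\Lambda=\langle\lambda\rangle$, where $\lambda$ is a Pisot number of degree $d\geq2$. Suppose that $S$ has a nontrivial action of one of the two stated regularities, and use the notation of §2. Our normalisation gives $\mathbb Z[\lambda]\subset A_0$. We will find $c_0>0$ such that
$$\mu[a,2a)\ge c_0\,\mu[0,a)\quad\text{for arbitrarily small }a>0.\tag{10}$$
This contradicts (2).

### 5.1. Derivatives of bounded variation

Take $M\geq\lambda$. View $[-1,\lambda)$ as a circle. Let $R$ be the irrational rotation given by $x\mapsto x+\lambda$ on $[-1,0)$ and by $x\mapsto x-1$ on $[0,\lambda)$. Realise these two branches by $g_1,g_2\in S$.

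Define $\hat R$ to be $\rho(g_1)$ on $h^{-1}[-1,0)$ and $\rho(g_2)$ on $h^{-1}[0,\lambda)$. This is a piecewise $C^1$ homeomorphism of the circle $h^{-1}[-1,\lambda)$. It is semiconjugate to $R$ by $h$, and $\log\hat R'$ has finite variation $V$.

Along every second convergent denominator $q$, the map $R^q$ is a rotation by an amount $a>0$ that tends to $0$. For small $a$, the map $\hat R^q$ sends $h^{-1}[0,a)$ onto $h^{-1}[a,2a)$. So (Q5) gives (10) with $c_0=e^{-V}$.

This also settles the $C^{1+\alpha_\lambda}$ case when $\alpha_\lambda=1$.

### 5.2. The critical Hölder exponent

Now suppose that $\rho$ is $C^{1+\alpha}$ with $\alpha=\alpha_\lambda<1$, so that $\vartheta^{-1}=\lambda^\alpha$. We will bound the distortion of certain small translations by contracting, translating, and expanding back. The next lemma supplies these translations. Let $\|\cdot\|$ be the $\ell^1$ norm on $\mathbb Z[\lambda]$ in the basis $1,\lambda,\dots,\lambda^{d-1}$.

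**Lemma 6.** *There are a constant $M_0$ and a finite set $\mathcal D\subset\mathbb Z[\lambda]$, depending only on $\lambda$, with the following property. For arbitrarily small positive $a\in\mathbb Z[\lambda]$, there are a constant $C_a$ and a sequence $(t_k)_{k\geq0}$ in $\mathbb Z[\lambda]$ such that*
$$t_0=a,\qquad|t_k|\le M_0,\qquad\lambda t_{k+1}-t_k\in\mathcal D,\qquad\|t_k\|\le C_a\vartheta^{-k}.$$

*Proof.* Identify $\mathbb Z[\lambda]$ with $\mathbb Z^d\subset\mathbb R^d$. Let $P$ be the matrix of multiplication by $\lambda$, and let $\pi:\mathbb R^d\to\mathbb R$ be the linear extension of the inclusion $\mathbb Z[\lambda]\subset\mathbb R$. Then $\pi P=\lambda\pi$.

Let $E$ be the $P$-invariant real line or plane associated with an eigenvalue of modulus $\vartheta$. Then $E\subset\ker\pi$, and $\|P^{-k}z\|\le C\vartheta^{-k}\|z\|$ for $z\in E$.

Every point of $\mathbb R^d$ is within $d/2$ of a lattice point, so infinitely many lattice points are within $d/2$ of $E$. Their images under $\pi$ are distinct and bounded. Taking differences gives arbitrarily small positive $a\in\mathbb Z[\lambda]$ with $\|a-z\|\le d$ for some $z\in E$.

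Put $t_0=a$, and choose lattice points $t_k$ with $\|t_k-P^{-k}z\|\le d$. Then $|t_k|\le d\lambda^{d-1}$ and $\|\lambda t_{k+1}-t_k\|\le d(\|P\|+1)$. The bound on $\|t_k\|$ follows from the bound on $\|P^{-k}z\|$. ∎

In the normalisation of §2, take $M\ge M_0+\lambda^{d-1}+3$.

**Distortion.** Let $J,J'\subset[-M,M]$ be nondegenerate compact intervals, and let $\gamma$ be the increasing affine map from $J$ onto $J'$. Define $\kappa(J,J')\in[0,\infty]$ to be the oscillation (supremum minus infimum) of
$$U\mapsto\log\frac{\mu(\gamma U)}{\mu(U)}$$
over all nondegenerate subintervals $U\subset J$. The function $\kappa$ is symmetric and satisfies the triangle inequality.

Each $\gamma\in\Gamma$ agrees on $[-M,M]\cap\gamma^{-1}[-M,M]$ with some $g\in S$. The mean value theorem and the Hölder continuity of $\log\rho(g)'$ give
$$\kappa(J,\gamma J)\le C_\gamma\,\mu(J)^\alpha\quad\text{whenever }J,\gamma J\subset[-M,M].\tag{11}$$

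For $0<\delta\le1$ put
$$H(\delta)=\int_{-M+1}^{M-1}\mu[y-\delta,y+\delta]^\alpha\,dy .$$
Fubini's theorem and Jensen's inequality give $H(\delta)=O(\delta^\alpha)$.

**Random contractions.** Let $\Phi(x)=\lambda x\bmod1$, and let $x$ have the invariant law from (Q6). Fix $n$, and for $0\le k\le n$ put
$$y_k=\Phi^{n-k}(x),\qquad J_k=y_k+\lambda^{-k}\big([0,1]-y_0\big).$$
Thus $J_0=[0,1]$, and $J_k$ has length $\lambda^{-k}$ and contains $y_k$. Also $J_{k+1}=\lambda^{-1}(J_k+i_k)$ for an integer $0\le i_k\le\lambda$. The $y_k$ all have the same bounded density, so
$$\mathbb E\,\mu(J_k+t)^\alpha\le C\,H(\lambda^{-k})\quad\text{for each fixed }t\text{ with }|t|\le M-3.\tag{12}$$

Take $a$ and $(t_k)$ from Lemma 6. The affine maps $J_k\to J_{k+1}$ and $J_k+t_k\to J_{k+1}+t_{k+1}$ belong to a finite subset of $\Gamma$ that is independent of $a$, $n$ and $x$. Since $\sum_kH(\lambda^{-k})<\infty$, (11) and (12) give
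$$\mathbb E\,\kappa(J_0,J_n)\le C_1,\qquad\mathbb E\,\kappa(J_0+a,J_n+t_n)\le C_1,\tag{13}$$
with $C_1$ independent of $a$ and $n$.

Write $t_n$ as a sum of $\|t_n\|$ terms $\pm\lambda^i$ with $0\le i<d$, ordered so that the partial sums have absolute value at most $M-3$. Then (11) and (12) give
$$\mathbb E\,\kappa(J_n,J_n+t_n)\le C\,\|t_n\|\,H(\lambda^{-n}).$$
By the triangle inequality, for every $n$,
$$\kappa\big([0,1],[a,1+a]\big)\le2C_1+C\,C_a\,\lambda^{n\alpha}H(\lambda^{-n}).\tag{14}$$
We now show that the last term tends to zero.

**The measure $\mu$ is singular on $[-M,M]$.** Integer translations within $[-M,M]$ distort $\mu$ by bounded factors, so it suffices to treat $[0,1]$.

Suppose that $\mu$ is not singular there. Then its distribution function has a finite positive derivative on a subset of $[0,1]$ of positive Lebesgue measure. For each $n$, the last interval $J_n=J_n(x)$ of the construction above contains $x$. By (13) and Fatou's lemma, $\liminf_n\kappa([0,1],J_n(x))<\infty$ for almost every $x$. We can therefore fix a point $x$ at which the derivative is finite and positive, and for which $\kappa([0,1],J_n(x))\le K<\infty$ along a subsequence.

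Let $\gamma_n$ be the increasing affine map from $[0,1]$ onto $J_n(x)$. For $0<t\le1$, differentiability at $x$ gives, along this subsequence,
$$\frac{\mu[0,t)}{\mu[0,1]}\le e^K\,\frac{\mu(\gamma_n[0,t))}{\mu(J_n(x))}\longrightarrow e^Kt .$$
But (2) implies $\mu[0,2^{-k})\ge c\,(2/3)^k$ for some $c>0$. This is a contradiction, so $\mu$ is singular.

**Conclusion.** By singularity, the functions $y\mapsto\mu[y-\delta,y+\delta]/\delta$ tend to $0$ almost everywhere on $[-M+1,M-1]$ as $\delta\to0$. They are bounded in $L^1$. Since $\alpha<1$, their $\alpha$-th powers are uniformly integrable. Hence $H(\delta)=o(\delta^\alpha)$.

Letting $n\to\infty$ in (14) gives $\kappa([0,1],[a,1+a])\le2C_1$. For $a<1/2$ it follows that
$$\frac{\mu[a,2a)}{\mu[0,a)}\ge e^{-2C_1}\frac{\mu[a,1+a]}{\mu[0,1]}\ge e^{-2C_1}\frac{\mu[\frac12,1]}{\mu[0,1]}>0 .$$
This is (10), so both obstructions in (b) are proved. ∎

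## 6. Smoothing in Pisot type

After rescaling, assume that $\Lambda=\langle\lambda\rangle$ and $A\subset\mathbb Z[\lambda^{\pm1}]$, with $\lambda$ Pisot. We conjugate the affine group so that it remains differentiable, while multiplication by $\lambda$ becomes tangent to the identity at $0$.

### The conjugacy

Choose a smooth $1$-periodic function $w$ that is positive off $\mathbb Z$, vanishes to infinite order on $\mathbb Z$, and has $\int_0^1w=1$. Put
$$f(x)=x+(\lambda-1)\int_0^xw,\qquad L=\max f'.$$
Then $f$ is a smooth diffeomorphism of $\mathbb R$ with $f'\ge1$ and $f(x+1)=f(x)+\lambda$. It is infinitely tangent to the identity at $0$.

By taking $\max w$ close to $1$, we can make $L$ as close to $\lambda$ as we wish. If $\lambda\notin\mathbb Z$ and $0<\alpha<\alpha_\lambda$, then $\vartheta\lambda^\alpha<1$, and we choose $w$ so that
$$\vartheta L^\alpha<1.\tag{15}$$

The function $f(x)-\lambda x$ is bounded. Hence $\lambda^{-n}f^n$ converges uniformly to a continuous nondecreasing map $\psi$ with
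$$\psi\circ f=\lambda\psi,\qquad\psi(0)=0,\qquad\sup_x|\psi(x)-x|<\infty.$$
If $x<y$, the distances $f^n(y)-f^n(x)$ increase at each step by at least
$$(\lambda-1)\min_z\int_z^{z+y-x}w>0.$$
They therefore tend to infinity. So $\psi(f^nx)\neq\psi(f^ny)$ for large $n$, and thus $\psi(x)\ne\psi(y)$. It follows that $\psi$ is a homeomorphism.

For $a\in\mathbb Z[\lambda^{\pm1}]$ put $\tau_a(x)=\psi^{-1}(\psi(x)+a)$.

**Lemma 7.** *If $\lambda\in\mathbb Z$, each $\tau_a$ is a $C^\infty$ diffeomorphism. Otherwise, under (15), each $\tau_a$ is a $C^{1+\alpha}$ diffeomorphism.*

*Proof.* If $\lambda\in\mathbb Z$, then $\psi(x+1)=\psi(x)+1$. Thus $\tau_a(x)=f^{-k}(f^k(x)+\lambda^ka)$ whenever $\lambda^ka\in\mathbb Z$, and this map is smooth.

Suppose $\lambda\notin\mathbb Z$. Constants below may depend on $a$. For large $k$ the trace of $\lambda^ka$ is an integer, so there are integers $m_k$ with $|\lambda^ka-m_k|\le C\vartheta^k$. Put
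$$\tau^{(n)}(x)=f^{-n}\big(f^n(x)+m_n\big).$$
Then $\psi(\tau^{(n)}x)=\lambda^{-n}(f^n(x)+m_n+O(1))\to\psi(x)+a$. So $\tau^{(n)}\to\tau_a$ pointwise.

For $k\le n$ put $E_k=|f^k(\tau^{(n)}x)-f^k(x)-m_k|$. We have $E_n=0$. Since $f'\ge1$ and $f(f^k(x)+m_k)=f^{k+1}(x)+\lambda m_k$, we also have
$$E_k\le E_{k+1}+|m_{k+1}-\lambda m_k|.$$
Hence, uniformly in $x$ and $n\ge k$,
$$|f^k(\tau^{(n)}x)-f^k(x)-m_k|\le C\vartheta^k.\tag{16}$$

The function $\varphi=\log f'$ is smooth and $1$-periodic, and
$$\log(\tau^{(n)})'=\sum_{k<n}\big(\varphi\circ f^k-\varphi\circ f^k\circ\tau^{(n)}\big).$$
By (16), the $k$-th term is uniformly $O(\vartheta^k)$. So these sums converge boundedly and pointwise to the continuous function $\sum_{k\geq0}U_k$, where
$$U_k=\varphi\circ f^k-\varphi\circ f^k\circ\tau_a,\qquad\|U_k\|_\infty\le C\vartheta^k .$$
Integrating the derivatives $(\tau^{(n)})'$ shows that $\tau_a$ is a $C^1$ diffeomorphism with $\log\tau_a'=\sum U_k$.

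For the Hölder estimate, put $\sigma_k=f^k\tau_af^{-k}$. Passing to the limit in (16) gives $\sigma_k(x)=x+m_k+O(\vartheta^k)$. The chain rule gives
$$\log\sigma_k'\circ f^k=\sum_{i\ge k}U_i=O(\vartheta^k).$$
Consequently $(\varphi-\varphi\circ\sigma_k)'=O(\vartheta^k)$. Since $U_k=(\varphi-\varphi\circ\sigma_k)\circ f^k$, we get $\|U_k'\|_\infty\le C\vartheta^kL^k$. Combining the two bounds on $U_k$ gives
$$|U_k(x)-U_k(y)|\le C\vartheta^k\min\big(1,L^k|x-y|\big)\le C(\vartheta L^\alpha)^k|x-y|^\alpha.$$
By (15) this is summable in $k$, so $\log\tau_a'$ is $\alpha$-Hölder. ∎

### End of the proof of (b) and (c)

Let $g$ be a lift to $\mathbb R$ of an element of $T$. Each affine piece $x\mapsto\lambda^kx+a$ of $g$ is conjugated by $\psi$ to $\tau_af^k$, which has the required regularity by Lemma 7.

At a break $b\in A$, the two pieces differ by a homothety of some ratio $\lambda^k$ centred at $b$. Its conjugate $\tau_bf^k\tau_b^{-1}$ has derivative $1$ at $\psi^{-1}(b)$. If $\lambda\in\mathbb Z$, it is infinitely tangent to the identity there. Thus $\psi^{-1}g\psi$ is a $C^{1+\alpha}$ diffeomorphism in case (b), and a $C^\infty$ diffeomorphism in case (c).

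All these maps commute with $\tau_r$, which has no fixed point. Choose a smooth compactly supported $\chi\ge0$ of integral $1$ that is positive on $[0,\tau_r(0)]$. A primitive of
$$\sum_{n\in\mathbb Z}(\chi\circ\tau_r^n)\,(\tau_r^n)'$$
is a diffeomorphism of the same regularity as $\tau_r$, and it conjugates $\tau_r$ to $x\mapsto x+1$. After this further conjugation, the action descends to an action of $T$ on $\mathbb R/\mathbb Z$. It has the required regularity and is topologically conjugate to the standard action. This completes the proof of the Theorem. ∎
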